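\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Aut}{\mathrm{Aut}}

\title[Higgs bundles and homomorphisms of fundamental groups]{Higgs bundles and homomorphisms of algebraic fundamental groups: An anabelian theorem without Galois action}
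\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a complete algebraically closed extension of $\Q_p$ and $X$ a smooth projective curve of genus at least two over $C$. The $p$-adic Simpson correspondence singles out the representations of $\pi_1(X)$ with zero Higgs field. Their complex counterparts, the unitary representations, do not depend on the complex structure. We show that over $C$ they determine the curve. More generally, the nonconstant morphisms from a connected smooth rigid space $S$ to $X$ correspond bijectively to the nondegenerate outer homomorphisms $\pi_1(S)\to\pi_1(X)$ which preserve the vanishing of Higgs fields. This is a form of Grothendieck's anabelian conjecture over an algebraically closed field. For projective curves it gives a short proof of Mochizuki's theorem, and extends its Hom form to $p$-adic fields with arbitrary perfect residue field. A curve whose canonical model is cut out by quadrics is already determined by the Hodge-Tate structure of its metabelian pro-$p$ fundamental group.
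\end{abstract}

\maketitle

\section{Introduction}
Narasimhan and Seshadri \cite{NS} identified the stable bundles of degree zero on a compact Riemann surface with the irreducible unitary representations of its fundamental group. Hitchin \cite{Hi} and Simpson \cite{Si} extended this to Higgs bundles and all semisimple representations, the unitary ones being those with zero Higgs field. Over $p$-adic fields, Deninger and Werner \cite{DW} attached representations to a large class of vector bundles, and Faltings \cite{Fa05} attached a Higgs bundle to every continuous representation. Lan, Sheng and Zuo \cite{LSZ} constructed a correspondence modulo $p$. They showed that the crystalline representations with trivial Hodge filtration are those which factor through the fundamental group of the closed fiber. So the $p$-adic analogue of unitarity depends on the curve. Much of the later work asks which Higgs bundles come from representations (see \cite{Xu}, \cite{XZ}, \cite{Bh}). We ask how much of the curve can be seen on the side of representations, and we show that all of it can.

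Let $C$ be a complete algebraically closed extension of $\Q_p$, where $p$ is any prime. Let $X$ be a smooth projective connected curve of genus $g\geq 2$ over $C$, and let $\Pi$ be either $\pi_1(X)$ or its maximal pro-$p$ quotient. All fundamental groups classify finite \'etale covers, and all homomorphisms of profinite groups are continuous. A representation means a continuous homomorphism to $\GL_r(C)$. It is \emph{monomial} if it is induced from a character of an open subgroup. For a connected smooth rigid space $S$ over $C$, a representation of $\pi_1(S)$ has \emph{zero Higgs field} if the associated generalized representation comes from a vector bundle on $S$. For proper $S$ this says that its Higgs bundle in the sense of \cite{Fa05}, \cite{He25} has $\theta=0$.

\begin{theorem}[Theorem \ref{main} and Proposition \ref{translation}]\label{intro main}
Let $S$ be a connected smooth rigid space over $C$. The map $f\mapsto f_*$ is a bijection from the set of nonconstant morphisms $S\to X$ onto the set of conjugacy classes of homomorphisms $\varphi:\pi_1(S)\to\Pi$ with the following properties:
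\begin{itemize}
\item[(a)] if a representation $\rho$ of $\Pi$ has zero Higgs field on $X$, then $\rho\circ\varphi$ has zero Higgs field on $S$;
\item[(b)] for some monomial representation $\rho$ of $\Pi$, the Higgs field of $\rho\circ\varphi$ is not zero.
\end{itemize}
It is enough to require \textup{(a)} for monomial representations.
\end{theorem}

There is no hypothesis on the field of definition or the reduction of $X$. The space $S$ need not be proper or algebraic; it may be a disc. When $S$ is a projective curve we get a Torelli theorem.

\begin{corollary}[Corollary \ref{torelli}]
Let $X,X'$ be smooth projective curves of genus at least two over $C$. An outer isomorphism $\pi_1(X')\cong\pi_1(X)$ comes from an isomorphism of curves if and only if it matches the representations with zero Higgs field.
\end{corollary}

For characters, condition (a) says that $\varphi$ respects the Hodge-Tate filtration on $H^1$. This filtration does not determine the curve. For most curves, one more step of the derived series suffices. Let $X_n\to X$ be the maximal abelian \'etale cover of exponent $p^n$.

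\begin{theorem}[Theorem \ref{metabelian}]
If $X$ is not hyperelliptic, trigonal or a plane quintic, then $X$ is determined by the maximal metabelian pro-$p$ quotient of $\pi_1(X)$ together with the Hodge-Tate filtrations on the spaces $H^1(X_n,\Z_p)\otimes C$.
\end{theorem}

Homomorphisms which commute with a Galois action respect Hodge-Tate filtrations, by a theorem of Tate. So Theorem \ref{intro main} contains Grothendieck's anabelian conjecture for projective curves, over the following fields.

\begin{corollary}[Corollary \ref{galois}]\label{intro galois}
Let $K$ be a subfield of a complete discretely valued field of characteristic zero with perfect residue field of characteristic $p$. Let $S$ and $X$ be smooth projective geometrically connected $K$-varieties, where $X$ is a curve of genus at least two. Then every open homomorphism $\pi_1(S)\to\pi_1(X)$ over the absolute Galois group of $K$ comes from a unique morphism $S\to X$.
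\end{corollary}

The closest earlier work is that of Mochizuki. He proved Corollary \ref{intro galois}, also for affine curves, when $K$ lies in a finitely generated extension of $\Q_p$ \cite{Mo99}. For isomorphisms he proved it when $K$ lies in a finitely generated extension of the completed maximal unramified extension of $\Q_p$ \cite{Mo03}. The Galois group is used throughout his proof (see also \cite{Fa98}). Without a Galois action, the tempered fundamental group is known to determine the dual graph of the stable reduction \cite{Mo06} and, for Mumford curves over $\overline{\Q}_p$, the Berkovich topological space \cite{Le}. Over the complex numbers there is the Torelli theorem of Hain and Pulte for the mixed Hodge structure on the fundamental group \cite{Ha}.

We take from \cite{Mo99} the overall strategy: Hodge-Tate theory gives a linear map on differential forms, and one must show that it preserves the equations of the canonical curve. Our argument for this step is different. It rests on the following result.

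\begin{theorem}[Theorem \ref{density}]
The holomorphic one-forms on the curves $X_n$ are dense in the space of sections of $\Omega_X\otimes\hO$ over $X_\infty=\varprojlim X_n$.
\end{theorem}

The linear map on forms turns out to be bounded, uniformly in $n$, so it extends to this larger space. There a quadratic relation between forms on $X$ becomes the statement that a certain cocycle is a coboundary, and an equivariant linear map preserves such statements. This last observation is a first-order case of the geometric Sen theory of Pan \cite{Pa}. The use of the radius on which a $\Z/p^n$-cover splits also appears in \cite{Le}. We do not address Faltings's question whether every semistable Higgs bundle of degree zero comes from a representation, and our results do not depend on it.

Section 2 introduces Hodge-Tate torsors and translates conditions (a) and (b) into their language. Section 3 proves the density theorem, and Section 4 proves Theorem \ref{intro main}. The other results are deduced in Section 5.

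\section{Hodge-Tate torsors}
Rigid spaces are regarded as adic spaces, and a classical point is a $C$-point. We fix a compatible system of $p$-power roots of unity and omit Tate twists until Section 5. We write $D$ for the open unit disc over $C$, with coordinate $t$.

We recall what we need from \cite{Sc1}, \cite{Sc2}. Let $S$ be a smooth rigid space over $C$, $\nu:S_{\text{pro\'et}}\to S_{\text{\'et}}$ the projection, and $\hO$ the completed structure sheaf. Then $\nu_*\hO=\sO$, and there is a functorial $\sO$-linear isomorphism $R^1\nu_*\hO\cong\Omega_S$ which sends the Kummer class of a unit $u$ to $du/u$ (Proposition 3.23 and Lemma 3.24 of \cite{Sc2}). For a vector bundle $E$ put $\widehat E=E\otimes\hO$. The Leray spectral sequence gives an exact sequence
\begin{equation}\label{leray}
0\to H^1(S,E)\to H^1(S_{\text{pro\'et}},\widehat E)\stackrel{\HT}{\longrightarrow}H^0(S,\Omega_S\otimes E).
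\end{equation}
In particular there is a $C$-linear \emph{Hodge-Tate map}
$$
\HT: H^1(S,\Z_p)\otimes C\to H^0(S,\Omega_S),
$$
and $\HT(c\cup s)=\HT(c)\otimes s$ for $s\in H^0(S,E)$. If $S$ is projective, then $H^i(S,\Z_p)\otimes C=H^i(S_{\text{pro\'et}},\hO)$ for all $i$, and the Hodge-Tate map is surjective with kernel $H^1(S,\sO)$.

On a disc this map is elementary.

\begin{lemma}\label{disc}
Let $c\in H^1(D,\Z_p)$. Then $|\HT(c)/dt|\leq 1$ on $D$, and $c$ is trivial modulo $p^n$ on the disc $|t|<|p|^{n+1}$.
\end{lemma}
\begin{proof}
Choose $r'<r<1$ in $|C^\times|$. The closed disc $D_r$ of radius $r$ has trivial Picard group. So on $D_r$ the class $c$ modulo $p^m$ is the Kummer class of a unit $u_m$, and $u_{m+1}=u_mv_m^{p^m}$ for units $v_m$. We may assume that all these units take the value $1$ at the origin. A unit $v$ on $D_r$ with $v(0)=1$ satisfies $|v-1|\leq|t|/r$. Hence the products $\prod_{j\geq m}v_j^{p^{j-m}}$ converge on $D_{r'}$. It follows that on $D_{r'}$ the $u_m$ converge to a unit $u$, and $u/u_m$ is a $p^m$-th power for all $m$. Thus $c|_{D_{r'}}$ is the Kummer class of $u$, and $|\HT(c)/dt|=|u'/u|\leq 1/r'$ there.

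The binomial series gives a $p^n$-th root of $u_n$ wherever $|u_n-1|<|p|^{n+1/(p-1)}$, in particular for $|t|<r|p|^{n+1}$. Both assertions follow on letting $r'$ tend to $1$.
\end{proof}

For the moment let $\Pi$ be any quotient of $\pi_1(X)$, and let $\widetilde X\to X$ be the corresponding $\Pi$-torsor. For an open subgroup $U\subset\Pi$ put $X_U=\widetilde X/U$. We only consider subgroups $U$ with
$$
\Hom(U,\Z_p)=H^1(X_U,\Z_p).
$$
This holds for all $U$ if $\Pi$ is $\pi_1(X)$ or its maximal pro-$p$ quotient.

A $\Pi$-torsor $P$ on $S$ is a compatible system of torsors under the finite quotients of $\Pi$. For connected $S$, isomorphism classes of $\Pi$-torsors are the same as conjugacy classes of homomorphisms $\pi_1(S)\to\Pi$. Put $S_U=P/U$. This is a finite \'etale cover of $S$, possibly disconnected. Pushing out the $U$-torsor $P\to S_U$ gives a map
$$
P^*:H^1(X_U,\Z_p)\otimes C\to H^1(S_U,\Z_p)\otimes C.
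$$

\begin{definition}
The torsor $P$ is \emph{Hodge-Tate at $U$} if $\HT(c)=0$ implies $\HT(P^*c)=0$ for all $c\in H^1(X_U,\Z_p)\otimes C$. In that case there is a unique linear map
$$
T_U:H^0(X_U,\Omega)\to H^0(S_U,\Omega)\quad\text{with}\quad T_U\circ\HT=\HT\circ P^*.
$$
The torsor is \emph{Hodge-Tate} if it is so at every $U$. It is then \emph{nondegenerate} if some $T_U$ is nonzero.
\end{definition}

By functoriality, the maps $T_U$ are compatible with shrinking $U$ and with pull-back along a morphism $S'\to S$. If $N\subset\Pi$ is open and normal, then $P^*$ commutes with the deck transformations by $\Pi/N$, and so does $T_N$.

\begin{example}\label{geometric}
Let $f:S\to X$ be a morphism and $P=f^*\widetilde X$. Then $P$ is Hodge-Tate, and $T_U$ is the pull-back of forms along the induced map $S_U\to X_U$. For connected $S$, the torsor is nondegenerate if and only if $f$ is not constant.
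\end{example}

A representation $\rho:\Pi\to\GL_r(C)$ defines the locally free $\hO$-module $P\times^{\Pi}\hO^r$ on $S$. This is the generalized representation mentioned in the introduction. So $\rho$ has zero Higgs field on $S$ if and only if this module is of the form $\widehat E$.

\begin{proposition}\label{translation}
Let $\Pi$ be $\pi_1(X)$ or its maximal pro-$p$ quotient, let $S$ be connected, and let $P$ be the torsor given by $\varphi:\pi_1(S)\to\Pi$.
\begin{itemize}
\item[(i)] If $\varphi$ satisfies condition \textup{(a)} of Theorem \ref{intro main} for monomial representations, then $P$ is Hodge-Tate.
\item[(ii)] If $P$ is Hodge-Tate, then it is nondegenerate if and only if $\varphi$ satisfies \textup{(b)}.
\item[(iii)] If $\varphi$ comes from a morphism, then it satisfies \textup{(a)} for all representations.
\end{itemize}
\end{proposition}
\begin{proof}
The functor $E\mapsto\widehat E$ is fully faithful, and vector bundles satisfy \'etale descent. So having zero Higgs field can be tested on a finite \'etale cover, and a direct sum has this property if and only if each summand has it. For characters we use Heuer's exact sequence
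$$
0\to \mathrm{Pic}(S)\to H^1(S_{\text{pro\'et}},\hO^\times)\xrightarrow{\HT\circ\log}H^0(S,\Omega_S),
$$
which holds for every smooth rigid space \cite{He22}. It shows that for $c\in\Hom(N,p^2\sO_C)$, with $N$ open and normal, the character $\exp(c)$ has zero Higgs field on $X_N$ if and only if $\HT(c)=0$. Likewise it has zero Higgs field on $S_N$ if and only if $\HT(P^*c)=0$.

The restriction of $\rho_c=\mathrm{Ind}_N^\Pi\exp(c)$ to $N$ is the sum of the conjugates of $\exp(c)$, and the two conditions on $c$ are invariant under conjugation. Hence $\rho_c$ has zero Higgs field on $X$ if and only if $\HT(c)=0$, and on $S$ if and only if $\HT(P^*c)=0$. Every class on every $X_U$ becomes such a $c$ after restriction and scaling. This proves (i), and shows that nondegeneracy implies (b).

Conversely, any monomial representation restricts on a small $N$ to a sum of characters $\exp(c)$. So it has zero Higgs field on $S$ if $T_N=0$. This proves (ii). Part (iii) holds because $f^*\widehat E=\widehat{f^*E}$.
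\end{proof}

\section{Differential forms on the abelian tower}
Let $\Gamma\cong\Z_p^{2g}$ be the maximal abelian pro-$p$ quotient of $\pi_1(X)$. Let $X_n\to X$ be the cover with group $\Gamma/p^n\Gamma$, and put $X_\infty=\varprojlim X_n$. Choose a basis $c_1,\dots,c_{2g}$ of $H^1(X,\Z_p)$ and put $\eta_i=\HT(c_i)$. These forms span $H^0(X,\Omega)$, so they have no common zero. We define a metric on $\Omega_X$ by
$$
|\omega|_x=\frac{|\omega(x)|}{\max_i|\eta_i(x)|},
$$
where $x$ is a point of rank one and the ratio is computed in any local frame. We pull this metric back to the tower and write $\|\cdot\|$ for the supremum norm. Put
$$
V=\bigcup_nH^0(X_n,\Omega),\qquad B=H^0(X_\infty,\widehat{\Omega}_X).
$$
The group $\Gamma$ acts on both spaces by isometries. The aim of this section is the following result.

\begin{theorem}\label{density}
The subspace $V$ is dense in $B$.
\end{theorem}

The proof compares the metric above with a second one, which is intrinsic to each curve $X_n$. Let $Y$ be a smooth projective curve of genus at least two over $C$, and $\sY$ its stable model over $\sO_C$. The dualizing sheaf $\omega_{\sY}$ generates an invertible $\sO_Y^+$-module $\Omega^+\subset\Omega_Y$ in the analytic topology. Let $|\cdot|^+$ be the corresponding metric. A form on an affinoid open subset lies in $\Omega^+$ if and only if $|\omega|_y^+\leq1$ at all classical points $y$. By an open disc in $Y$ we mean an open subspace isomorphic to $D$. The next lemma collects known facts. What matters is that the constants do not depend on $Y$.

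\begin{lemma}\label{stable}
\begin{itemize}
\item[(i)] Every classical point $y$ lies in a largest open disc $D_y\subset Y$. For any coordinate $\tau:D_y\cong D$ one has $|d\tau|^+=1$ on $D_y$.
\item[(ii)] The map $H^1(Y,\Omega^+)\to H^1(Y,\Omega_Y)$ is injective.
\item[(iii)] $p^2H^0(Y,\Omega^+)\subset\HT\big(H^1(Y,\Z_p)\otimes\sO_C\big)\subset H^0(Y,\Omega^+)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The complement of the skeleton of $\sY$ is a disjoint union of open discs, and no point of this skeleton has a neighborhood isomorphic to a disc (\cite{BPR}, \S\S3--4). So $D_y$ is the component of the complement which contains $y$. It may be the formal fiber of a smooth point, and then $d\tau$ generates $\omega_{\sY}$ for a local coordinate $\tau$. Otherwise it lies in the formal fiber of a node, an annulus with a coordinate $z$ such that $dz/z$ generates $\omega_{\sY}$. In that case $z=z(y)(1+\tau)$ defines a coordinate $\tau$ on $D_y$, and $dz/z=d\tau/(1+\tau)$. Finally, the derivative of an automorphism of $D$ has absolute value one.

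(ii) The ringed space $(Y,\sO_Y^+)$ is the limit of the formal models of $Y$, and the semistable models are cofinal among them. For a semistable model $\sY'$, the map $h:\sY'\to\sY$ contracts trees of rational curves, so $Rh_*\sO=\sO$. Hence $H^1(Y,\Omega^+)=H^1(\sY,\omega_{\sY})$. By duality this is $\sO_C$, which has no torsion.

(iii) The second inclusion follows from (i) and Lemma \ref{disc}. For the first, let $J$ be the Jacobian, $j:Y\to J$ an Abel-Jacobi map, and $G$ the formal group of the semi-abelian scheme $\mathrm{Pic}^0_{\sY/\sO_C}$. The group $G$ is $p$-divisible. Its module of invariant forms is $\omega_G=H^1(\sY,\sO)^\vee$, which $j^*$ identifies with $H^0(\sY,\omega_{\sY})=H^0(Y,\Omega^+)$. By a theorem of Fargues (\cite{Far}, Th\'eor\`eme II.1.1; see also \cite{Sc2}, \S4), the forms $du/u$ with $u\in\Hom(G,\widehat{\mathbb G}_m)$ generate a submodule of $\omega_G$ which contains $p^2\omega_G$. For odd $p$ it even contains $p^{1/(p-1)}\omega_G$.

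Let $u$ be such a homomorphism. Since $T_pG$ is a direct summand of $T_pJ$, the map $T_pu$ extends to an element $c$ of $\Hom(T_pJ,\Z_p)=H^1(Y,\Z_p)$. The generic fiber of $G$ is an open subgroup of $J$. Over it, the cover $p^n:J\to J$ is induced from the cover $p^n:G\to G$, so that $c$ becomes the Kummer class of $u$. Thus $\HT(c)=j^*(du/u)$ near the base point, and therefore on all of $Y$.
\end{proof}

On the tower, the two metrics agree up to the factor $|p|^n$ and a bounded error.

\begin{lemma}\label{comparison}
There is a constant $\kappa>0$ such that, for all $n$, all classical points $y\in X_n$ and all forms $\omega$ defined near $y$,
$$
\kappa\,|p|^n\,|\omega|_y\leq|\omega|_y^+\leq|p|^n\,|\omega|_y .
$$
Here $|\cdot|^+$ refers to the stable model of $X_n$.
\end{lemma}
\begin{proof}
We have to show that $\kappa|p|^n\leq\max_i|\eta_i|_y^+\leq|p|^n$. The pull-back of $c_i$ is divisible by $p^n$ in $H^1(X_n,\Z_p)$. So the upper bound follows from Lemma \ref{stable} (iii).

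For the lower bound, let $x\in X$ be the image of $y$, and let $t$ be a coordinate on $D_x$ which vanishes at $x$. By Lemma \ref{disc}, the cover $X_n\to X$ splits over $|t|<|p|^{n+1}$. The sheet through $y$ is an open disc with coordinate $t'=t/p^{n+1}$, so it lies in $D_y$. A coordinate $\tau$ on $D_y$ is bounded by one, whence $|d\tau/dt'|\leq1$. Therefore
$$
|\eta_i|_y^+=\Big|\frac{\eta_i}{d\tau}(y)\Big|\geq\Big|\frac{\eta_i}{dt'}(y)\Big|=|p|^{n+1}\,|\eta_i|_x^+,
$$
where the last norm refers to the stable model of $X$. The function $\max_i|\eta_i|_x^+$ is continuous and positive on the compact Berkovich space of $X$. So it has a positive lower bound.
\end{proof}

Next we approximate an element of $B$ locally.

\begin{lemma}\label{local}
Let $\sigma\in B$ and $\varepsilon>0$. There exist $n$, a finite cover of $X_n$ by affinoid open subsets $W_a$, and forms $\omega_a\in\Omega(W_a)$, such that $|\sigma-\omega_a|\leq\varepsilon$ on the preimage of $W_a$ in $X_\infty$.
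\end{lemma}
\begin{proof}
Cover $X$ by finitely many affinoids $W$ on which $\Omega$ is free, and write $W_n$, $W_\infty$ for the preimages of $W$. After scaling, it suffices to approximate a function $f\in\hO^+(W_\infty)$ locally within $|p|^{k-3}$, for any given $k$. We have $\hO^+/p^k=\sO^+/p^k$, and the sections of this sheaf over $W_\infty$ come from a finite level (Lemmas 4.2 and 3.16 of \cite{Sc1}). So for some $n$ there are an \'etale cover $W'\to W_n$ and a function $h\in\sO^+(W')$ which represents $f$ modulo $p^k$, and whose two pull-backs to $W'\times_{W_n}W'$ agree modulo $p^k$.

Let $x$ be any point of $W_n$, and $x'$ a point of $W'$ above it. Let $L\subset L'$ be the completed residue fields of their rank one generizations. Two $L$-embeddings of $L'$ in an algebraic closure define a point of $W'\times_{W_n}W'$. Hence the conjugates of $h(x')\in L'$ over $L$ differ from each other by at most $|p|^k$. Ax's lemma \cite{Ax} says that an algebraic element whose conjugates are within $\delta$ of each other is within $\delta|p|^{-p/(p-1)^2}$ of the base field. Now $p/(p-1)^2\leq2$, and the residue field of $x$ is dense in $L$. So there is a function $f_x$ defined near $x$ with $|h-f_x|<|p|^{k-3}$ in $L'$.

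The locus $|h-f_x|\leq|p|^{k-3}$ is then an open neighborhood of $x'$. Its image in $W_n$ is an open neighborhood of $x$, over which $|f-f_x|\leq|p|^{k-3}$. We conclude by the quasi-compactness of $W_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $\sigma\in B$ and $\lambda\in C^\times$. Apply Lemma \ref{local} with $\varepsilon=|\lambda|$. On $W_a\cap W_b$ we have $|\omega_a-\omega_b|\leq|\lambda|$. By Lemma \ref{comparison}, the differences $\omega_a-\omega_b$ form a \v{C}ech cocycle with values in $\lambda p^n\Omega^+$. This cocycle is a coboundary in $\Omega$. By Lemma \ref{stable} (ii) it is a coboundary in $\lambda p^n\Omega^+$. That is,
$$
\omega_a-\omega_b=\beta_a-\beta_b,\qquad\beta_a\in\lambda p^n\Omega^+(W_a).
$$
The other half of Lemma \ref{comparison} gives $|\beta_a|\leq|\lambda|/\kappa$. The forms $\omega_a-\beta_a$ glue to a form $\omega\in H^0(X_n,\Omega)$, and $\|\sigma-\omega\|\leq|\lambda|\max(1,\kappa^{-1})$. Since $\kappa$ does not depend on $n$, this tends to zero with $\lambda$.
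\end{proof}

\section{An anabelian correspondence}
By Proposition \ref{translation} and Example \ref{geometric}, Theorem \ref{intro main} follows from the next statement.

\begin{theorem}\label{main}
Let $\Pi$ be $\pi_1(X)$ or its maximal pro-$p$ quotient, and let $S$ be a connected smooth rigid space over $C$. Then $f\mapsto f^*\widetilde X$ is a bijection from the set of nonconstant morphisms $S\to X$ onto the set of isomorphism classes of nondegenerate Hodge-Tate $\Pi$-torsors on $S$.
\end{theorem}

The main step uses only a small quotient of the fundamental group. Let $\Delta$ be the maximal metabelian pro-$p$ quotient of $\pi_1(X)$, and let $U_n\subset\Delta$ be the kernel of $\Delta\to\Gamma/p^n\Gamma$. The subgroup of the pro-$p$ fundamental group belonging to $X_n$ contains the first derived subgroup, so its commutator subgroup contains the second. Hence $\Hom(U_n,\Z_p)=H^1(X_n,\Z_p)$. Put $H=H^0(X,\Omega)$, and let
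$$
R=\ker\big(H\otimes H\to H^0(X,\Omega^{\otimes2})\big)
$$
be the space of quadratic relations.

\begin{proposition}\label{relations}
Let $P$ be a $\Delta$-torsor on a smooth rigid space $S$ which is Hodge-Tate at $U_n$ for all $n\geq 0$. Put $T=T_{U_0}$. If $\sum_j\alpha_j\otimes s_j\in R$, then
$$
\sum_jT(\alpha_j)\,T(s_j)=0\quad\text{in }H^0(S,\Sym^2\Omega_S).
$$
\end{proposition}

Up to a scalar, every tangent vector at a classical point of $S$ is the derivative of a morphism $D\to S$. So it suffices to treat the case $S=D$, and we do so until the end of the proof. Put $D_n=P/U_n$ and $D_\infty=\varprojlim D_n$. The maps $T_{U_n}$ fit together to a $\Gamma$-equivariant map on $V$, which we also denote by $T$.

\begin{lemma}\label{bounded}
For $\omega\in H^0(X_n,\Omega)$ one has $|T\omega/dt|\leq|p|^{-3}\|\omega\|$ on $D_n$. Consequently $T$ extends to a $\Gamma$-equivariant linear map
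$$
T:B\to H^0(D_\infty,\widehat\Omega_D).
$$
\end{lemma}
\begin{proof}
By scaling, it suffices to prove the bound $|p|^{-3}$ when $\|\omega\|\leq1$. Then $p^{-n}\omega\in H^0(X_n,\Omega^+)$ by Lemma \ref{comparison}. By Lemma \ref{stable} (iii) there is a class $c\in H^1(X_n,\Z_p)\otimes\sO_C$ with $\omega=p^{n-2}\HT(c)$. Thus
$$
T\omega=p^{n-2}\,\HT(P^*c).
$$
Let $y$ be a classical point of $D_n$, with image $t_0\in D$. The cover $D_n\to D$ is given by the classes $P^*c_i$ modulo $p^n$. By Lemma \ref{disc}, applied with the coordinate $t-t_0$, it splits over $|t-t_0|<|p|^{n+1}$. So $y$ lies in an open disc of $D_n$ with coordinate $t'=(t-t_0)/p^{n+1}$. On this disc Lemma \ref{disc} gives $|\HT(P^*c)/dt'|\leq1$. Hence
$$
|(T\omega/dt)(y)|\leq|p|^{n-2}\,|p|^{-n-1}=|p|^{-3}.
$$
The ring $\hO^+(D_\infty)$ is $p$-adically complete. So the last assertion follows from Theorem \ref{density}.
\end{proof}

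We now describe $R$ in terms of the $\Gamma$-module $B$. We identify $\Hom(\Gamma,H)$ with $H^1(X,\Z_p)\otimes H$. Then $\HT\otimes1$ maps it onto $H\otimes H$.

\begin{lemma}\label{cocycle}
An element of $H\otimes H$ lies in $R$ if and only if it equals $(\HT\otimes1)(\beta)$ for some $\beta\in\Hom(\Gamma,H)$ of the form
$$
\beta(\gamma)=\gamma\sigma-\sigma,\qquad\sigma\in B.
$$
\end{lemma}
\begin{proof}
A homomorphism $\beta=\sum_jb_j\otimes s_j$, with $b_j\in\Hom(\Gamma,C)$, is a section of $\widehat\Omega$ over $X_\infty\times_XX_\infty=X_\infty\times\Gamma$. It is a \v{C}ech cocycle for the cover $X_\infty\to X$, and its class is
$$
[\beta]=\sum_jb_j\cup s_j\in H^1(X_{\text{pro\'et}},\widehat\Omega).
$$
The first \v{C}ech cohomology of a cover injects into $H^1$. Moreover a section of $\widehat\Omega$ over $X_\infty\times\Gamma$ is determined by its values at points, hence by its restrictions to the slices $X_\infty\times\{\gamma\}$. So $[\beta]=0$ if and only if there is $\sigma\in B$ with $\beta(\gamma)=\gamma\sigma-\sigma$ for all $\gamma$. In that case $\sum_j\HT(b_j)s_j=\HT[\beta]=0$, which proves one direction.

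Conversely, lift a given element of $R$ to some $\beta$. Then $\HT[\beta]=0$, so $[\beta]\in H^1(X,\Omega)$ by (\ref{leray}). By Serre duality, $[\beta]=b\cup s$ for some $s\in H$ and some $b\in H^1(X,\sO)=\ker\HT$. Then $\beta-b\otimes s$ lifts the same element and has class zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relations}]
By Lemma \ref{cocycle} we may write the given relation as $\sum_j\HT(b_j)\otimes s_j$, where
$$
\sum_jb_j(\gamma)\,s_j=\gamma\sigma-\sigma
$$
for some $\sigma\in B$ and all $\gamma\in\Gamma$. Applying the map $T$ of Lemma \ref{bounded}, we get
$$
\sum_jb_j(\gamma)\,Ts_j=\gamma(T\sigma)-T\sigma
$$
on $D_\infty$. As in the previous proof, this says that $\sum_jP^*b_j\cup Ts_j$ vanishes in $H^1(D_{\text{pro\'et}},\widehat\Omega_D)$. Its image under $\HT$ is
$$
\sum_j\HT(P^*b_j)\otimes Ts_j=\sum_jT(\HT(b_j))\otimes Ts_j.
$$
So this sum is zero.
\end{proof}

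By the theorem of Enriques, Babbage and Petri (\cite{ACGH}, Ch.~III \S3), a curve which is not hyperelliptic, trigonal or a plane quintic is embedded by its canonical map as an intersection of quadrics. This applies to all large Galois covers of $X$.

\begin{lemma}\label{gonality}
Let $Y\to X$ be a connected Galois \'etale cover of degree greater than $180$. Then $Y$ is not hyperelliptic, trigonal or a plane quintic.
\end{lemma}
\begin{proof}
The genus of $Y$ exceeds $180$, so $Y$ is not a plane quintic. Suppose that $Y$ has a map of degree two or three to $\P^1$. By Castelnuovo's inequality this map is unique up to $\PGL_2(C)$. So the Galois group $G$ acts on $\P^1$. As $G$ acts freely on $Y$, the stabilizer in $G$ of any point of $\P^1$ has order at most three. In particular the image of $G$ in $\PGL_2(C)$ has order greater than $60$. It is therefore cyclic or dihedral, and has a subgroup of order greater than $30$ with a fixed point. This is a contradiction.
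\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be a nondegenerate Hodge-Tate torsor. Call an open normal subgroup $N\subset\Pi$ \emph{small} if its index exceeds $180$ and $T_N\neq0$. Small subgroups are cofinal. Let $N$ be small. The group $\Pi/N$ permutes the components of $S_N$ transitively, and $T_N$ is equivariant. So $T_N$ is nonzero on every component of $S_N$, and hence on every nonempty open subset.

We first construct a morphism $f_N:S_N\to X_N$. Let $W\subset S_N$ be a connected affinoid open subset on which the tangent bundle is free. Its ring of functions $A$ is a regular domain, with fraction field $F$. Evaluation of forms on vector fields gives a nonzero $F$-linear map
$$
\delta_N:H^0(W,T_W)\otimes_AF\to H^0(X_N,\Omega)^\vee\otimes_CF,\qquad v\mapsto\big(\omega\mapsto\langle T_N\omega,v\rangle\big).
$$
The group $N$ is $\pi_1(X_N)$ or its maximal pro-$p$ quotient. So we may apply Proposition \ref{relations} to the curve $X_N$ and to the push-out of the $N$-torsor $P\to S_N$. It shows that every quadric containing the canonical curve $X_N$ vanishes identically on the image of $\delta_N$. By Lemma \ref{gonality}, this image is a linear subspace of the affine cone over $X_N$. Since $X_N$ contains no line, the image has dimension one. It therefore defines a point of $X_N(F)$. A rational map from a regular scheme to an abelian variety is defined everywhere (\cite{BLR}, \S8.4), and $X_N$ is closed in its Jacobian. So this point extends to a morphism $\Spec\,A\to X_N$. The resulting morphisms $W\to X_N$ agree generically on overlaps, and they glue to $f_N$.

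By construction, $f_N$ sends a general point $s$ to the unique point $y$ such that the forms $\omega$ with $(T_N\omega)(s)=0$ are the forms vanishing at $y$. As $T_N$ is equivariant, so is $f_N$. As the maps $T_N$ are compatible, so are the maps $f_N$ for different small $N$. Hence they descend to one morphism $f:S\to X$, and they define an isomorphism of torsors $P\cong f^*\widetilde X$. By Example \ref{geometric}, $f$ is not constant. This proves surjectivity.

Finally, let $f'$ be any morphism with $P\cong f'^*\widetilde X$, and let $f'_N:S_N\to X_N$ be the induced map. By Example \ref{geometric}, $T_N$ is the pull-back along $f'_N$. So $f'_N$ has the property which characterizes $f_N$ at a general point. Thus $f'_N=f_N$ and $f'=f$.
\end{proof}

\begin{remark}\label{mumford}
Nondegeneracy cannot be replaced by the surjectivity of $\varphi$. Let $S$ be a Mumford curve of genus $2g$. The profinite completion of its Schottky group is a quotient of $\pi_1(S)$, and it surjects onto $\Pi$. The resulting torsor is trivial on the members of an affinoid cover of $S$. So it is Hodge-Tate, with $T_U=0$ for all $U$.
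\end{remark}

\section{Applications}
When the source is a projective curve, condition (b) can be replaced by a topological one.

\begin{corollary}\label{torelli}
Let $X'$ be a smooth projective connected curve over $C$. A homomorphism $\varphi:\pi_1(X')\to\Pi$ is induced, up to conjugation, by a nonconstant morphism $X'\to X$ if and only if it satisfies condition \textup{(a)} and $\varphi^*:H^2(\Pi,\Z_p)\to H^2(X',\Z_p)$ is nonzero. In particular:
\begin{itemize}
\item[(i)] an outer isomorphism $\pi_1(X')\cong\pi_1(X)$ comes from an isomorphism of curves if and only if it satisfies \textup{(a)};
\item[(ii)] the group of outer automorphisms of $\Pi$ which preserve the representations with zero Higgs field is the finite group $\Aut(X)$.
\end{itemize}
\end{corollary}
\begin{proof}
The conditions are necessary, since a nonconstant morphism has nonzero degree. Suppose that $\varphi$ satisfies (a) and that its torsor is degenerate. Then $\varphi^*$ maps $H^1(X,\Z_p)$ into $H^1(X',\sO)$. The cup product vanishes on this subspace, because $H^2(X',\sO)=0$. The group $H^2(\Pi,\Z_p)=H^2(X,\Z_p)$ is generated by cup products, so $\varphi^*$ vanishes on it. The first assertion now follows from Theorem \ref{main}. In (i) and (ii) the two curves have the same genus, so a nonconstant morphism between them is an isomorphism.
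\end{proof}

The proof of Theorem \ref{main} also gives a recipe for the curve. The group $\Delta$ determines $\Gamma$ and the $\Gamma$-modules $H^1(X_n,\Z_p)=\Hom(U_n,\Z_p)$. By the \emph{Hodge-Tate structure} of $\Delta$ we mean the family of subspaces $H^1(X_n,\sO)\subset\Hom(U_n,C)$, $n\geq0$.

\begin{theorem}\label{metabelian}
The space $H$ and the space of relations $R\subset H\otimes H$ can be reconstructed functorially from $\Delta$ with its Hodge-Tate structure. If $X$ is not hyperelliptic, trigonal or a plane quintic, then any smooth projective curve $X'$ with isomorphic data is isomorphic to $X$.
\end{theorem}
\begin{proof}
The space $V$, with its $\Gamma$-action and its subspace $H$, is the union of the quotients $\Hom(U_n,C)/H^1(X_n,\sO)$. Let $\|\cdot\|_n$ be the quotient of the supremum norm on $\Hom(U_n,C)$. Lemmas \ref{stable} (iii) and \ref{comparison} give
$$
\kappa\,\|\omega\|\leq|p|^{-n}\|\omega\|_n\leq|p|^{-2}\|\omega\|,\qquad\omega\in H^0(X_n,\Omega).
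$$
So $\limsup_n|p|^{-n}\|\cdot\|_n$ is a norm on $V$ equivalent to $\|\cdot\|$. The space $B$ is complete, so it is the completion of $V$ by Theorem \ref{density}. Lemma \ref{cocycle} now describes $R$.

For the second assertion, we get a linear isomorphism between the canonical projective spaces of $X'$ and $X$ which matches the quadrics through the two canonical images. Since $X$ is the intersection of its quadrics, the canonical map of $X'$ is a nonconstant morphism $X'\to X$. The two curves have the same genus, so it is an isomorphism.
\end{proof}

\begin{remark}
The abelian quotient $\Gamma$ is not enough. For a Mumford curve, $H^1(X,\sO)$ is spanned by the characters of the Schottky group, which form a direct summand of rank $g$ in $H^1(X,\Z_p)$. So all Mumford curves of genus $g$ have isomorphic Hodge-Tate filtrations on $H^1$.
\end{remark}

We end with the arithmetic case. Let $K_0$ be a subfield of a complete discretely valued field $K$ of characteristic zero with perfect residue field of characteristic $p$. Let $C$ be the completion of an algebraic closure of $K$, and write $G_{K_0}$, $G_K$ for the absolute Galois groups. Let $S$ and $X$ be smooth projective geometrically connected $K_0$-varieties, with $X$ a curve of genus at least two. Let $\Pi$ be $\pi_1(X_C)$ or its maximal pro-$p$ quotient, and let
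$$
1\to\Pi\to\Pi^{\mathrm{ar}}\to G_{K_0}\to1
$$
be the corresponding quotient of $\pi_1(X)$.

\begin{corollary}\label{galois}
The map $f\mapsto f_*$ is a bijection from the set of nonconstant $K_0$-morphisms $S\to X$ onto the set of $\Pi$-conjugacy classes of open homomorphisms $\pi_1(S)\to\Pi^{\mathrm{ar}}$ over $G_{K_0}$.
\end{corollary}
\begin{proof}
Injectivity follows from Theorem \ref{main}. Let $\varphi$ be an open homomorphism over $G_{K_0}$, and let $\bar\varphi:\pi_1(S_C)\to\Pi$ be its restriction. This has open image. We show that its torsor is Hodge-Tate and nondegenerate.

Let $N\subset\Pi$ be open and normal. Let $Y=(X_C)_N$, and let $Z$ be the connected cover of $S_C$ belonging to $\bar\varphi^{-1}(N)$. They have models $Y'$, $Z'$ over a finite extension $K'$ of $K$, for which $\bar\varphi^*:H^1(Y,\Z_p)\to H^1(Z,\Z_p)$ is $G_{K'}$-equivariant. With the Tate twist restored, $\HT\circ\bar\varphi^*$ restricts to an equivariant $C$-linear map
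$$
H^1(Y',\sO)\otimes_{K'}C\to H^0(Z',\Omega)\otimes_{K'}C(-1).
$$
This map is zero, since $C(-1)$ has no nonzero $G_{K'}$-invariants \cite{Ta}. The other components of $(S_C)_N$ are translates of $Z$ under $\Pi/N$. So the torsor is Hodge-Tate at every such $N$, and hence at every open subgroup.

The map $\bar\varphi^*$ is injective on $H^1(X_C,\Z_p)$. If $T_\Pi$ were zero, then $H^1(X_C,\Z_p)\otimes C$ would be a $G_K$-stable subspace of $H^1(S,\sO)\otimes_{K_0}C$. Such a subspace is spanned by invariant vectors, because $C^{G_K}=K$. By Tate's theorem again, the Hodge-Tate map of $X_C$ would vanish, which is absurd.

Theorem \ref{main} and GAGA now give a unique nonconstant morphism $f:S_C\to X_C$ inducing $\bar\varphi$. There are only finitely many nonconstant morphisms $S_C\to X_C$, by the theorem of de Franchis. So $f$ is defined over the algebraic closure of $K_0$. Its Galois conjugates induce the same outer homomorphism, since $\bar\varphi$ extends to $\varphi$. By uniqueness $f$ is defined over $K_0$.

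After a conjugation, $f_*$ and $\varphi$ agree on $\pi_1(S_C)$. For $\alpha\in\pi_1(S)$, the element $f_*(\alpha)^{-1}\varphi(\alpha)$ of $\Pi$ then centralizes the open subgroup $\bar\varphi(\pi_1(S_C))$. For every sufficiently small open normal subgroup $N$, it therefore acts trivially on the first cohomology of $(X_C)_N$. Hence it acts trivially on the forms and on the canonically embedded curve, so it lies in $N$. Thus it is the identity, and $\varphi=f_*$.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves I}, Grundlehren Math. Wiss. 267, Springer, 1985.

\bibitem[Ax]{Ax} J. Ax, Zeros of polynomials over local fields: the Galois action, J. Algebra 15 (1970), 417--428.

\bibitem[BPR]{BPR} M. Baker, S. Payne, J. Rabinoff, On the structure of non-Archimedean analytic curves, Contemp. Math. 605 (2013), 93--121.

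\bibitem[Bh]{Bh} B. Bhatt, Non-abelian $p$-adic Hodge theory and stacks, arXiv:2611.13877.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[DW]{DW} C. Deninger, A. Werner, Vector bundles on $p$-adic curves and parallel transport, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 553--597.

\bibitem[Fa98]{Fa98} G. Faltings, Curves and their fundamental groups (following Grothendieck, Tamagawa and Mochizuki), S\'eminaire Bourbaki, Exp. 840, Ast\'erisque 252 (1998), 131--150.

\bibitem[Fa05]{Fa05} G. Faltings, A $p$-adic Simpson correspondence, Adv. Math. 198 (2005), 847--862.

\bibitem[Far]{Far} L. Fargues, L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld et applications cohomologiques, in: Progr. Math. 262, Birkh\"auser, 2008.

\bibitem[Ha]{Ha} R. Hain, The geometry of the mixed Hodge structure on the fundamental group, Proc. Sympos. Pure Math. 46, Part 2 (1987), 247--282.

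\bibitem[He22]{He22} B. Heuer, Line bundles on rigid spaces in the $v$-topology, Forum Math. Sigma 10 (2022), e82.

\bibitem[He25]{He25} B. Heuer, A $p$-adic Simpson correspondence for smooth proper rigid varieties, Invent. Math. 240 (2025).

\bibitem[Hi]{Hi} N. Hitchin, The self-duality equations on a Riemann surface, Proc. London Math. Soc. 55 (1987), 59--126.

\bibitem[LSZ]{LSZ} G. Lan, M. Sheng, K. Zuo, Semistable Higgs bundles and representations of algebraic fundamental groups: Positive characteristic case, arXiv preprint, 2012.

\bibitem[Le]{Le} E. Lepage, Resolution of nonsingularities for Mumford curves, Publ. Res. Inst. Math. Sci. 49 (2013), 861--891.

\bibitem[Mo99]{Mo99} S. Mochizuki, The local pro-$p$ anabelian geometry of curves, Invent. Math. 138 (1999), 319--423.

\bibitem[Mo03]{Mo03} S. Mochizuki, Topics surrounding the anabelian geometry of hyperbolic curves, in: Galois groups and fundamental groups, MSRI Publ. 41 (2003), 119--165.

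\bibitem[Mo06]{Mo06} S. Mochizuki, Semi-graphs of anabelioids, Publ. Res. Inst. Math. Sci. 42 (2006), 221--322.

\bibitem[NS]{NS} M. S. Narasimhan, C. S. Seshadri, Stable and unitary vector bundles on a compact Riemann surface, Ann. of Math. 82 (1965), 540--567.

\bibitem[Pa]{Pa} L. Pan, On locally analytic vectors of the completed cohomology of modular curves, Forum Math. Pi 10 (2022), e7.

\bibitem[Sc1]{Sc1} P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties, Forum Math. Pi 1 (2013), e1.

\bibitem[Sc2]{Sc2} P. Scholze, Perfectoid spaces: a survey, in: Current Developments in Mathematics 2012, International Press, 2013, 193--227.

\bibitem[Si]{Si} C. Simpson, Higgs bundles and local systems, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[Ta]{Ta} J. Tate, $p$-divisible groups, in: Proceedings of a Conference on Local Fields, Springer, 1967, 158--183.

\bibitem[Xu]{Xu} D. Xu, Parallel transport for Higgs bundles over $p$-adic curves, arXiv:2201.06697.

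\bibitem[XZ]{XZ} D. Xu, X. Zhu, $p$-adic representations for rank-two nilpotent Higgs bundles, arXiv:2611.39643.

\end{thebibliography}

\end{document}
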